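\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}

\newcommand{\C}{\mathbb C}
\newcommand{\BA}{\mathbb A}
\newcommand{\BP}{\mathbb P}
\newcommand{\BD}{\mathbb D}
\newcommand{\CY}{\mathcal Y}
\newcommand{\CQ}{\mathcal Q}
\newcommand{\CN}{\mathcal N}
\newcommand{\CW}{\mathcal W}
\newcommand{\CS}{\mathcal S}
\newcommand{\bj}{\mathbf j}
\newcommand{\eps}{\varepsilon}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\sing}{\mathrm{sing}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\lt}{lt}
\DeclareMathOperator{\Hur}{Hur}

\begin{document}

\title[Spectral decomposition of quantum periods]
{Spectral decomposition of quantum periods\\ of Fano $G$-varieties}
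\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Teleman has proposed that the Gromov--Witten theory of a variety with an action of a reductive group decomposes like a representation, with flag varieties as the irreducibles and symplectic reductions as the multiplicity spaces. We formulate and prove such a decomposition for quantum periods. It holds for every action of a connected reductive group on a Fano manifold, and needs no hypothesis on the reductions, which may be singular.

The proof computes the limit of a space of rational curves under horospherical contraction. As an application, we express the quantum period of every Fano manifold with an action of complexity one in terms of a flag variety and spaces of branched covers of the line.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a complex Fano manifold. Its quantum period is the generating function of the genus zero Gromov--Witten invariants
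$$
g_X(\beta)=\big\la\,[\mathrm{pt}]\,\psi^{-K_X\cdot\beta-2}\,\big\ra_{0,1,\beta},
\qquad \beta\in H_2(X),
$$
where $g_X(0)=1$, and $g_X(\beta)=0$ for all other classes with $-K_X\cdot\beta<2$. It is the invariant by which $X$ is matched with its mirror \cite{CCGGK}. This paper determines what an action of a connected reductive group $G$ on $X$ implies about these numbers.

The model for the answer is the formula
$$
\dim H^0(X,L)=\sum_\omega \dim V_\omega\cdot\dim\Hom_G(V_\omega,H^0(X,L))
$$
for a linearized line bundle $L$. The first factor counts sections on a flag variety. The second counts highest weight vectors, which are functions on a quotient by a maximal unipotent subgroup. We show that the formula survives when counts of sections are replaced by counts of rational curves.

We begin by recalling where the problem comes from. We then state the results, fix notation, and record some standard facts about cones and rational curves.

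\subsection{Background}

In \cite{Te}, Teleman outlined a representation theory in which compact groups act on Fukaya categories. Its simple objects come from flag varieties. A general Hamiltonian space is expected to decompose over them, with multiplicities given by its symplectic reductions at coadjoint orbits.

The part of this program which has been developed furthest passes from the equivariant theory of $X$ to the theory of one smooth or orbifold quotient. We mention the work of Pomerleano--Teleman \cite{PT} on anticanonical quotients, Woodward's quantum Kirwan map \cite{Wo}, and its compatibility with shift operators \cite{Go}. Our concern is the opposite direction, the reconstruction of $X$ from its reductions. For a torus, Iritani \cite{Ir} has conjectured that this is achieved by a Fourier transform. For a nonabelian group, we know of no published general result. One obstacle is that the multiplicity spaces can be singular enough that their Gromov--Witten invariants are not defined.

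The reductions of $X$ at all coadjoint orbits are torus quotients of one space, its quotient by a maximal unipotent subgroup \cite{GJS}. We attach a period directly to that space. The definition is modelled on the work of Givental \cite{Gi} and Braverman \cite{Br}, who express $J$-functions through equivariant volumes of spaces of quasimaps. Related enumerative descriptions of quantum periods are due to Mandel \cite{Ma} and Johnston \cite{Jo}.

Our main tool is Popov's horospherical contraction \cite{Po}; see \cite{HMM} for its symplectic meaning. Gaitsgory--Nadler applied it to quasimaps into spherical varieties in \cite{GN2}. In \cite[Section 4.2]{GN1} they describe quasimaps into a horospherical variety with a dense orbit by finite maps from Drinfeld's compactifications. Proposition~\ref{product} below is an analogue with no dense orbit.

\subsection{Main result}

Call an irreducible affine variety $V$ \emph{admissible} if $\C[V]$ is factorial and $V$ has rational singularities. Suppose a torus acts on $V$, and let $n$ be a cocharacter. A \emph{curve of degree $n$} is a map $\gamma:\BA^1\to V$ whose \emph{leading term}
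$$
\lt(\gamma)=\lim_{t\to\infty}n(t)^{-1}\gamma(t)
$$
exists in $V$. It is \emph{regular} if its image and its leading term lie in the smooth locus $V^\reg$.

If $x\in\C[V]$ has weight $\chi$, then $x(\gamma(t))$ is a polynomial of degree at most $\la\chi,n\ra$. Give the coefficient of $t^{\la\chi,n\ra-j}$ the weight $j$. The curves with a fixed leading term then form a cone in a weighted affine space. We define the \emph{period}
$$
p_V(n)=\deg\,\overline{\{\text{regular curves of degree $n$ with leading term $v$}\}},
$$
where $v\in V$ is general and the degree is the one recalled in Section~\ref{prelim}. For example, if $V$ is a vector space whose coordinates have weights $\chi_i$, then $p_V(n)=\prod_i1/\la\chi_i,n\ra!$. If $V$ is the spectrum of the Cox ring of a Fano manifold $X$, then $p_V=g_X$ by Proposition~\ref{cox}.

Replacing $G$ by a finite cover, we assume throughout that its derived group is simply connected. Fix a Borel subgroup $B=TU_B$. For an admissible $G$-variety $Y$, consider
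$$
\pi:Y\to Z=\Spec\C[Y]^{U_B}.
$$
Let $P\supset B$ be the largest parabolic subgroup to which all weights of $\C[Z]$ extend as characters. Write $U$ for its unipotent radical, $P^-$ for the opposite parabolic, and $A=P/[P,P]$. Put
$$
H^\circ=G/[P^-,P^-],\qquad H=\Spec\C[H^\circ].
$$
The torus $A$ acts on $Z$, and $T\times A$ acts on $H$ by $(s,a)h=sha^{-1}$. Both varieties are admissible.

For a prime divisor $D\subset Z$, let $c_D$ be the number of $U$-orbits in the fiber of $\pi$ over a general point of $D$ if $U$ acts freely on that fiber. Otherwise put $c_D=0$. Only finitely many $D$ have $c_D\ne1$, and each of them is defined by a function of some weight $\chi_D$. For a cocharacter $n$ of $A$ with $p_Z(n)\neq0$, the integers $\la\chi_D,n\ra$ are nonnegative, and we set
$$
c(n)=\prod_{c_D\ne 1}c_D^{\la\chi_D,n\ra},\qquad 0^0=1.
$$
Terms with $p_Z(n)=0$ are omitted from the sums below.

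\begin{thm}\label{main}
Let $Y$ be an admissible $G$-variety. For every cocharacter $d$ of $T$,
$$
p_Y(d)=\sum_{n\in\Lambda_A}p_H(d,n)\,c(n)\,p_Z(n),
$$
and only finitely many terms are nonzero.
\end{thm}

Here $\Lambda_A$ is the cocharacter lattice of $A$. The kernel $p_H(d,n)$ depends only on $G$ and $P$, and plays the part of a weight multiplicity.

Now let $G$ act on a Fano manifold $X$. Let $Y$ be the spectrum of the Cox ring of $X$, and let $S$ be the torus with character lattice $\Pic(X)$. Linearizing a basis of $\Pic(X)$ gives an action of $G\times S$ on $Y$. We form $Z$ and $c$ for this action, and denote the parabolic subgroup by $P\times S$. We identify $H_2(G/P^-)$ with the span of the images of the simple coroots in the cocharacter lattice of $P/[P,P]$.

\begin{thm}\label{fano}
For every action of $G$ on a Fano manifold $X$, and every $\beta\in H_2(X)$,
$$
g_X(\beta)=\sum_{e\in H_2(G/P^-)}g_{G/P^-}(e)\;c(e,\beta)\;p_Z(e,\beta).
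$$
\end{thm}

A section of $L$ which is a highest weight vector of highest weight $\omega$ has degree $L\cdot\beta-\la\omega,e\ra$ on the curves counted by $p_Z(e,\beta)$. In terms of generating functions, the sum over $e$ is a constant term in the Novikov variables of the flag variety. It is therefore an integral over a family of Teleman's simple objects.

When the reduction $M=(X\times G/B)/\!/G$ is a Fano manifold and the quotient is well behaved, the formula involves only Gromov--Witten invariants:
$$
g_X(\beta)=\sum_eg_{G/B^-}(e)\,g_M(e,\beta).
$$
The precise hypotheses are in Corollary~\ref{smooth}. When the action has complexity one, we evaluate $p_Z$ in Theorem~\ref{one}, with no smoothness assumption on the reductions.

Teleman's proposal is categorical, and the identities above are our formulation of its content for quantum periods. We prove nothing about Fukaya categories, or about the other components of the $J$-function.

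\subsection{Notation}

All varieties are complex. We write $H_2(X)$ for $\Hom(\Pic(X),\mathbb Z)$. A function or differential form $\varphi$ has \emph{weight} $\chi$ if $s^*\varphi=\chi(s)\varphi$ for all $s$ in the torus. With this convention, $U_B$-invariant functions have antidominant weights. We write $2\rho_P$ for the sum of the roots in $U$, and $V_f$ for the locus in $V$ where $f\ne0$.

Let a torus act on a variety $V$, not necessarily affine. A cocharacter $n$ defines a bundle $V_n\to\BP^1$ with fiber $V$, trivialized over $\BA^1$. Its sections are the curves of degree $n$, and $\lt$ is evaluation at $\infty$. We write $Q^n(V)$ for the reduced space of sections, and $Q^n_v(V)$ for the fiber of $\lt$ over $v$. An irreducible family of curves is \emph{dominant} if its leading terms are dense in $V$.

If $V$ is admissible, then $V^\reg$ carries a nowhere vanishing volume form $\omega_V$. By Rosenlicht's theorem on units, any connected linear group acting on $V$ scales $\omega_V$ by a character. We denote this character by $\kappa_V$. The normal bundle of a regular curve of degree $n$ has degree $\la\kappa_V,n\ra$.

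\subsection{Cones and free sections}\label{prelim}

A \emph{cone} is a closed $\C^\times$-stable subscheme $C$ of an affine space whose coordinates have positive weights. If $\dim C=m$, its degree is
$$
\deg C=\lim_{q\to1}(1-q)^m\sum_j\dim\C[C]_j\,q^j.
$$
Equivalently, the localized equivariant integral of $1$ over $C$ is $\hbar^{-m}\deg C$. The empty cone has degree zero. The degree depends only on the $m$-dimensional cycle of $C$, and is multiplicative on products. If an equivariant map of cones sends only the vertex to the vertex, then it is finite, and push-forward of cycles along it preserves degree. For affine $V$, a nonempty $Q^n_v(V)$ is a cone with vertex $t\mapsto n(t)v$.

A section of a smooth fibration over $\BP^1$ is \emph{free} if its normal bundle is globally generated.

\begin{lem}\label{free}\cite[Section II.3]{Ko}
Let a torus act on a smooth quasi-projective variety $W$.

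(1) At a free section with normal bundle $N$, the scheme of sections of $W_n$ is smooth of dimension $\dim W+\deg N$, and evaluation at any point of $\BP^1$ is smooth.

(2) The general member of a dominant family is free.

(3) A general deformation of a free section avoids a given closed subset of $W$ of codimension at least two, and meets a given reduced divisor transversally.
\end{lem}

In particular, for $V$ admissible and $v$ general, the regular curves in $Q^n_v(V)$ form a smooth variety of pure dimension $\la\kappa_V,n\ra$, if there are any. By generic flatness the degree of its closure is independent of $v$. Thus $p_V(n)$ is well defined.

We also need an analytic statement. Let $\BD$ be a disk with coordinate $\eta$.

\begin{lem}\label{kodaira}
Let $\CW\to\BP^1\times\BD$ be a submersion of complex manifolds, and let $s$ be a free section of its restriction to $\eta=0$. The sections of $\CW\to\BP^1$ close to $s$ form a complex manifold $\CS$, and evaluation at any point of $\BP^1$ is a submersion. The function $\eta$ is constant on each section and defines a submersion $\CS\to\BD$.
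\end{lem}

\begin{proof}
The normal bundle of $s$ in $\CW$ is an extension of the trivial line bundle by a globally generated bundle. Hence it is globally generated and has no $H^1$. Apply Kodaira's completeness theorem \cite{Kd}.
\end{proof}

We shall apply this to manifolds obtained by gluing, which need not be Hausdorff. That does no harm: distinct points of $s$ lie over distinct points of $\BP^1$, so $s$ has a Hausdorff neighborhood.

\section{Affine $G$-varieties}

Fix an admissible $G$-variety $Y$, and put $R=\C[Y]$. Choose a nonzero weight vector $f\in\C[Z]$ whose weight $\chi_f$ extends to no parabolic subgroup larger than $P$. A suitable product of weight vectors has this property. After multiplying by one more, we may assume $Z_f$ is smooth.

We use the local structure theorem in the following form, valid for any irreducible affine $G$-variety.

\begin{thm}\label{lst}\cite{BLV}, \cite[Section 2]{Kn}
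The map $\pi:Y_f\to Z_f$ is a trivial $U$-torsor.
\end{thm}

Thus $\dim Y=\dim U+\dim Z$, and $c_D=1$ unless $D$ is a component of $\{f=0\}$.

\subsection{Structure of the unipotent quotient}

\begin{lem}\label{quotient}
The variety $Z$ is admissible. The inverse image of a prime divisor $D\subset Z$ is a prime divisor dominating $D$, and $\pi$ is smooth at its general point. The inverse image of $Z^\sing$ has codimension at least two.
\end{lem}

\begin{proof}
The variety $Z$ is the quotient of $Y\times\Spec\C[G/U_B]$ by $G$. Hence it is of finite type, and has rational singularities by \cite{Bo}. The group $U_B$ is connected and has no characters. It therefore fixes the units of $R$ and the prime factors of any invariant function. It follows that $\C[Z]$ is factorial, and that its primes remain prime in $R$.

If $x$ is an equation of $D$, then $xR\cap\C[Z]=x\C[Z]$, so $\pi^{-1}(D)$ dominates $D$. The map $\pi^{-1}(D)\to D$ is generically smooth, and $x$ is a reduced equation of both divisors. This proves the smoothness assertion. Finally, a divisorial component of $\pi^{-1}(Z^\sing)$ would be $U_B$-stable. It would thus be of the form $\pi^{-1}(D)$, with $D\subset Z^\sing$, contrary to normality.
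\end{proof}

\begin{lem}\label{sheets}
Let $D$ be a component of $\{f=0\}$ such that $U$ acts freely at a general point of $\pi^{-1}(D)$. Then $c_D>0$, and there is a dense open $A$-stable subset $D^\circ\subset D$ with the following property. Each point of $D^\circ$ has an analytic neighborhood $O\subset Z^\reg$, with $O\setminus D\subset Z_f$, over which $\pi$ has holomorphic sections $\sigma_1,\dots,\sigma_{c_D}$ such that the maps
$$
U\times O\to Y,\qquad (u,z)\mapsto u\sigma_j(z),
$$
are open embeddings. Their images cover $\pi^{-1}(O)$ and are pairwise disjoint over $D$.
\end{lem}

\begin{proof}
Put $E=\pi^{-1}(D)$. Choose a dense open $U$-stable subset $E^\circ\subset E$ along which $\pi$ is smooth, and which is a $U$-torsor over a variety $E^\circ/U$. This variety has the same dimension as $D$, so it is finite \'etale over a dense open subset of $D$.

For general $z\in D$, the fiber $E^\circ_z$ is dense in $E_z$. It is a finite union of $U$-orbits, and orbits of a unipotent group on an affine variety are closed. Hence $E_z=E^\circ_z$, and $c_D$ is the degree of $E^\circ/U\to D$. Take one local section of $\pi$ through each orbit in $E_z$. Together with Theorem~\ref{lst}, this gives the property on a dense open subset of $D$. The property is preserved by $T$, so we may replace that subset by the union of its translates.
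\end{proof}

\begin{lem}\label{delta}
There is a weight vector $\delta\in\C[Z]$ whose zero set is the union of the divisors with $c_D=0$, and whose weight $\chi_\delta$ satisfies
$$
\kappa_Y=\kappa_Z+2\rho_P+\chi_\delta.
$$
\end{lem}

\begin{proof}
Contract $\omega_Y$ with the vector fields given by a basis of the Lie algebra of $U$. The result has weight $\kappa_Y-2\rho_P$. By Theorem~\ref{lst}, it equals $\delta\cdot\pi^*\omega_Z$ for a unit $\delta$ on $Z_f$. At a general point of $\pi^{-1}(D)$, the form $\pi^*\omega_Z$ is regular and nonzero by Lemma~\ref{quotient}. The contraction is regular there, and vanishes exactly when the stabilizer in $U$ has positive dimension. Since $U$ has no nontrivial finite subgroups, Lemma~\ref{sheets} shows that this happens exactly when $c_D=0$.
\end{proof}

\subsection{The variety $H$}\label{secH}

The ring $\C[G]$ is factorial, and $[P^-,P^-]$ is connected with no characters. Hence $\C[H]$ is factorial. As a normal spherical variety, $H$ has rational singularities \cite{Po}. The complement of $H^\circ$ in $H$ has codimension at least two.

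The open $P$-orbit in $H^\circ$ is $UA\simeq U\times A$. The $U_B$-invariant functions on $H$ are spanned by the functions $\theta_\chi(ua)=\chi(a)$, where $\chi$ runs over the antidominant characters of $P$. Theorem~\ref{lst} applied to $H$ shows that $\theta_{\chi_f}$ is nonzero exactly on $UA$.

The $G$-invariant volume form on $H^\circ$ restricts on $UA$ to $(2\rho_P)(a)^{-1}du\wedge da$, where $du$ and $da$ are invariant volume forms. Therefore
\begin{equation}\label{kH}
\la\kappa_H,(d,n)\ra=\la2\rho_P,n\ra.
\end{equation}
A character $\chi$ of $G$ is a unit on $H$ of weight $(\chi,-\chi)$, and so is a nonzero constant on any curve. Taking $\chi=\kappa_Y$, we find
\begin{equation}\label{kY}
\la\kappa_Y,d\ra=\la\kappa_Y,n\ra\qquad\text{if } Q^{(d,n)}(H)\neq\emptyset.
\end{equation}

\subsection{Horospherical contraction}\label{seccontr}

We recall the construction of \cite{Po}. Let $R_{(\chi)}\subset R$ be the $G$-submodule generated by the functions of weight $\chi$ on $Z$. Its other weights are obtained from $\chi$ by adding positive roots. Fix a regular dominant cocharacter $\lambda$ of $T$, and put
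$$
\CY=\Spec\bigoplus_\chi\eps^{-\la\chi,\lambda\ra}R_{(\chi)}[\eps].
$$
The sum is a finitely generated subalgebra of $R[\eps^{\pm1}]$. Thus $\CY$ is an irreducible affine $G$-variety over the $\eps$-line, with fibers $\CY_\eps=Y$ for $\eps\ne0$.

Sending a function $x\in\C[Z]$ of weight $\chi$ to $\eps^{-\la\chi,\lambda\ra}x$ defines a map $\Pi:\CY\to Z$, and identifies $\C[\CY]^{U_B}$ with $\C[Z][\eps]$. On $\CY_\eps$, for $\eps\neq0$, we have $\Pi=\lambda(\eps)^{-1}\pi$. Put $\CY_f=\Pi^{-1}(Z_f)$. By Theorem~\ref{lst},
\begin{equation}\label{torsor}
(\Pi,\eps):\CY_f\to Z_f\times\BA^1\quad\text{is a $U$-torsor.}
\end{equation}

For $y\in Y$ and $\eps\ne0$, put $y_\eps=\lambda(\eps)y\in\CY_\eps$. Our description of the weights of $R_{(\chi)}$ shows that $(y,\eps)\mapsto y_\eps$ extends to a morphism $Y\times\BA^1\to\CY$. It satisfies $\Pi(y_\eps)=\pi(y)$. At the point $y_0$, all weight vectors in $\eps^{-\la\chi,\lambda\ra}R_{(\chi)}$ of weight other than $\chi$ vanish. Hence
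$$
y_0=\iota(\pi(y))
$$
for a section $\iota:Z\to\CY_0$ of $\Pi$. Evaluation at $\iota(z)$ is a lowest weight vector, or zero, in the dual of each isotypic component. So $\iota$ is $P^-$-equivariant, with $P^-$ acting on $Z$ through $A$.

Fix a section $\sigma$ of $\pi$ over $Z_f$, and put $\Omega=U\times Z_f$. By \eqref{torsor}, we have an isomorphism
\begin{equation}\label{triv}
\Omega\times\BA^1\simeq\CY_f,\qquad(u,z,\eps)\mapsto u\cdot\sigma(z)_\eps,
\end{equation}
which for $\eps=0$ sends $(u,z)$ to $u\iota(z)$.

Define $\mu:H^\circ\times Z\to\CY_0$ by $\mu(g,z)=g\iota(z)$. It extends to $H\times Z$ because the target is affine.

\begin{lem}\label{central}
The induced map $H^\circ\times^AZ\to\CY_0$ is proper and surjective, and is an isomorphism over $G\cdot(\CY_f\cap\CY_0)$. The inverse image of $\CY_f$ in $H\times Z$ is $UA\times Z_f$.
\end{lem}

\begin{proof}
The map is proper because $G/P^-$ is complete and $\iota$ is a closed embedding. The ideal of its image is $G$-stable. It contains no nonzero $U_B$-invariant since $\Pi\iota$ is the identity, and so it is zero. The formula $f(\Pi\mu(h,z))=\theta_{\chi_f}(h)f(z)$ holds on $UA\times Z$, hence everywhere, and gives the last assertion. The remaining one follows from this, \eqref{triv}, and $G$-equivariance.
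\end{proof}

\section{Spaces of curves}

\subsection{Curves in an admissible variety}

Let a torus act on an admissible variety $V$. Choose an equivariant projective resolution $\varrho:V'\to V$ which is an isomorphism over $V^\reg$ and such that $\varrho^{-1}(V^\sing)$ is a divisor. A curve $\zeta$ with leading term in $V^\reg$ lifts uniquely to a curve $\zeta'$ in $V'$.

\begin{lem}\label{dim}
A dominant irreducible component $C$ of $Q^n(V)$ satisfies
$$
\dim C\le\dim V+\la\kappa_V,n\ra.
$$
If equality holds, there is a dense subset $C^\circ\subset C$, open in $Q^n(V)$, which $\zeta\mapsto\zeta'$ maps isomorphically onto an open set of free sections in $Q^n(V')$.
\end{lem}

\begin{proof}
The space $Q^n(V')$ is a countable union of varieties, and $Q^n(V')\to Q^n(V)$ is bijective over the curves with leading term in $V^\reg$. Hence a dense open subset of $C$ is the isomorphic image of a subvariety of $Q^n(V')$. The general member $\zeta'$ of this subvariety is free by Lemma~\ref{free}(2). Since $V$ has rational singularities, $\varrho^*\omega_V$ is regular on $V'$. The degree of the normal bundle of $\zeta'$ is $\la\kappa_V,n\ra$ minus the number of zeros of $\varrho^*\omega_V$ along $\zeta'$. Both assertions now follow from Lemma~\ref{free}(1).
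\end{proof}

Equality can hold for a component all of whose members meet $V^\sing$, because $V$ may have crepant divisors. Such components do not count towards $p_V(n)$, and dimension alone will not keep them out of our degeneration. We shall exclude them using the next proposition, which says that their members cannot be moved off the singular locus even locally.

\begin{prop}\label{rigid}
Suppose equality holds in Lemma~\ref{dim}. Let $\zeta_0\in C^\circ$ and $t_0\in\BA^1$ satisfy $\zeta_0(t_0)\in V^\sing$. Let
$$
\Psi:(\BA^1\times C\times\BD,\ (t_0,\zeta_0,0))\to V
$$
be a holomorphic germ with $\Psi(t,\zeta,0)=\zeta(t)$. Then the germ $\Psi^{-1}(V^\sing)$ has codimension one.
\end{prop}

\begin{proof}
Put $\Sigma=\Psi^{-1}(V^\sing)$. As $\zeta_0$ meets $V^\sing$ at finitely many points, $\Sigma$ is finite over $C\times\BD$. Suppose it has codimension at least two. Then its image in $C\times\BD$ is a proper analytic germ.

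Take local coordinates on $C$ at $\zeta_0$, and let $K$ be a small ball in a general linear subspace of dimension $\dim V$ through $\zeta_0$. Then $K\times\BD$ is not contained in the image of $\Sigma$. So for a small disk $\Delta$ around $t_0$ and all small $\eta\ne0$, the set
$$
\Sigma_\eta=\{(t,\zeta)\in\Delta\times K:\Psi(t,\zeta,\eta)\in V^\sing\}
$$
has codimension at least two. Evaluation at $t_0$ is a submersion from $C^\circ$ to $V'$. We may therefore also assume that $(t,\zeta)\mapsto(t,\zeta'(t))$ is an open embedding of $\Delta\times K$ in $V'_n$.

Let $\Delta'\subset\Delta$ be a smaller closed disk around $t_0$. After shrinking $\Delta$, $K$ and $\BD$, the map
$$
(t,\zeta,\eta)\mapsto(t,\Psi(t,\zeta,\eta),\eta)
$$
is an open embedding of $(\Delta\setminus\Delta')\times K\times\BD$ in $(\Delta\setminus\Delta')\times V^\reg\times\BD$. Use it to glue $\Delta\times K\times\BD$ to $V'_n|_{\BP^1\setminus\Delta'}\times\BD$. The result is a manifold $\CW$ with a submersion to $\BP^1\times\BD$. The maps $\Psi$ and $\varrho$ define a map $\CW\to V_n$. For $\eta=0$, the gluing reproduces a neighborhood of the free section $\zeta_0'$ in $V'_n$.

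By Lemma~\ref{kodaira}, there are sections of $\CW$ with $\eta\ne0$ arbitrarily close to $\zeta_0'$. Since evaluation is a submersion, we may choose them to avoid $\Sigma_\eta$. Their images are points of $Q^n(V)$ which tend to $\zeta_0$ and do not meet $V^\sing$ over $\Delta'$.

On the other hand, every $\zeta\in Q^n(V)$ close to $\zeta_0$ lies in $C^\circ$, so $\zeta'$ is close to $\zeta'_0$. By Rouch\'e's theorem, $\zeta'$ meets the divisor $\varrho^{-1}(V^\sing)$ over $\Delta'$. This is a contradiction.
\end{proof}

\subsection{Curves in a Fano manifold}

Let $X$ be a Fano manifold, and let $Y$ be the spectrum of its Cox ring. This ring is finitely generated \cite{BCHM} and factorial \cite{EKW}, and $Y$ is log terminal \cite{GOST}. Hence $Y$ is admissible. It contains an $S$-torsor $\widehat X\to X$ as an open subset whose complement has codimension at least two. Here $\Lambda_S=H_2(X)$.

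The following is a form of the graph space argument of \cite{Gi,Br}.

\begin{prop}\label{cox}
For $\beta\in H_2(X)$, we have $p_Y(\beta)=g_X(\beta)$.
\end{prop}

\begin{proof}
Let $y\in\widehat X$ be general, with image $x\in X$, and put $m=-K_X\cdot\beta$. The space $Q^\beta_y(\widehat X)$ is the space of maps $\BP^1\to X$ of class $\beta$ sending $\infty$ to $x$. By Lemma~\ref{free}, these maps are free, and they are dense among the regular curves in $Q^\beta_y(Y)$. A nonconstant free map has anticanonical degree at least two. So the assertion is clear unless $m\ge2$, which we now assume.

Choose a very ample line bundle $L$ and a basis of its sections. Let $\mathbb L$ be the weighted affine space of tuples of polynomials of degree at most $L\cdot\beta$ whose coefficients in that degree are the values of the basis at $y$. There is an evident map $Q^\beta_y(Y)\to\mathbb L$, injective on $Q^\beta_y(\widehat X)$. A curve mapping to the vertex stays in the fiber of $\widehat X$ over $x$ for $t\ne0$, and so is the vertex. Thus $p_Y(\beta)$ is the degree of the closure $\Gamma$ of $Q^\beta_y(\widehat X)$ in $\mathbb L$.

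Let $\mathcal G$ be the stack of genus zero stable maps to $X\times\BP^1$ of class $(\beta,1)$ which have no vertical component over $\infty$ and take the value $x$ there. It has virtual dimension $m$. Replacing vertical components by base points gives a proper equivariant map $\mathcal G\to\mathbb L$ \cite{Gi}. The fixed locus in $\mathcal G$ is the fiber of $\overline M_{0,1}(X,\beta)$ over $x$, and its virtual normal bundle has Euler class $\hbar(\hbar-\psi)$. By virtual localization \cite{GP}, the equivariant integral of $1$ over $[\mathcal G]^{\mathrm{vir}}$ is $\hbar^{-m}g_X(\beta)$.

It remains to show that $[\mathcal G]^{\mathrm{vir}}$ pushes forward to $[\Gamma]$. Maps with no vertical component are unobstructed, so it suffices to see that the others have image of dimension less than $m$. For each of finitely many choices of discrete data, such an image point is determined by a based map $\varphi$ of class $\beta_0$, and by the points $t_1,\dots,t_k$ at which trees of classes $\beta_1,\dots,\beta_k$ are attached. Here $k\ge1$. As $x$ is general, $\varphi$ depends on $-K_X\cdot\beta_0$ parameters.

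If $-K_X\cdot\beta_i=1$, then $\varphi(t_i)$ lies on a rational curve of anticanonical degree one. Such curves sweep out a closed subset not containing $x$, so there are finitely many choices of $t_i$. In all cases, therefore, $t_i$ contributes at most $-K_X\cdot\beta_i-1$ parameters. The total is at most $m-k$.
\end{proof}

\section{The product map}

We return to an arbitrary admissible $G$-variety $Y$, and fix $d\in\Lambda_T$. Let $\CQ\subset Q^d(\CY)$ be the open set of curves with leading term in $\CY_f$. The function $\eps$ has weight zero, so it is constant on each curve. By \eqref{triv}, the leading term defines a map
$$
\CQ\to\Omega\times\BA^1.
$$
Let $\CQ_0$ be the locus $\eps=0$.

For $n\in\Lambda_A$, let $Q^n_H\subset Q^{(d,n)}(H^\circ)$ consist of the curves with leading term in $U\subset UA$. Right translation identifies $Q^n_H\times A$ with an open subset of $Q^{(d,n)}(H^\circ)$. Let $Q^n_Z\subset Q^n(Z)$ consist of the curves with leading term in $Z_f$. Applying $\mu$ pointwise gives a map over $\Omega$,
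$$
\mu:Q^n_H\times Q^n_Z\to\CQ_0.
$$

\subsection{Properties of the map $\mu$}

\begin{prop}\label{product}
The map $\bigsqcup_nQ^n_H\times Q^n_Z\to\CQ_0$ is bijective. For $(u,z)\in\Omega$, the map of cones
$$
\mu:Q^{(d,n)}_u(H)\times Q^n_z(Z)\to Q^d_{u\iota(z)}(\CY_0)
$$
is finite.
\end{prop}

\begin{proof}
Let $\gamma\in\CQ_0$ have leading term $u\iota(z)$. By Lemma~\ref{central}, it lifts uniquely to a section of $(H^\circ\times^AZ)_d$. This projects to a section of $(G/P^-)_d$, along which we pull back the $A$-torsor $H^\circ_d$. We obtain an $A$-torsor on $\BP^1$, trivialized at $\infty$ by $u$. Such a torsor is given by a unique cocharacter and has no automorphisms. Hence $\gamma=\mu(h,\zeta)$ for a unique $n$ and a unique $(h,\zeta)\in Q^n_H\times Q^n_Z$.

For the second assertion, suppose $\mu(h,\zeta)$ is the vertex $d(t)u\iota(z)$. For $t\ne0$ this point lies in $\CY_f$. By Lemma~\ref{central},
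$$
h(t)=d(t)\,u\,a(t)^{-1},\qquad\zeta(t)=a(t)z
$$
for a morphism $a:\C^\times\to A$. The condition $\lt(h)=u$ forces $a=n$, so $(h,\zeta)$ is the vertex.
\end{proof}

\begin{lem}\label{apart}
Let $C_H\subset Q^n_H$ and $C_Z\subset Q^n_Z$ be irreducible components. For general $(h,\zeta)\in C_H\times C_Z$, we have $h(t)\in UA$ whenever $f(\zeta(t))=0$.
\end{lem}

\begin{proof}
The polynomials $\theta_{\chi_f}(h(t))$ and $f(\zeta(t))$ have constant degrees, so having no common root is an open condition. It can be achieved by replacing $h(t)$ with $h(t+t_0)$, and these translations preserve $C_H$.
\end{proof}

\section{Degeneration}

Let $\CN\subset\CQ$ be the closure of the set of free regular curves in the fibers $\CY_\eps=Y$ with $\eps\ne0$. It is reduced, of pure dimension $\dim Y+\la\kappa_Y,d\ra+1$. Let $\CN_0\subset\CN$ be the Cartier divisor $\eps=0$.

\subsection{The limit cycle}

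\begin{thm}\label{cycle}
The components of $\CN_0$ which dominate $\Omega$ are exactly the closures of the sets $\mu(C_H\times C_Z)$, where

(1) $n\in\Lambda_A$ satisfies $\la\chi_\delta,n\ra=0$;

(2) $C_H$ is a component of $Q^n_H$ dominating $U$;

(3) $C_Z$ is a dominant component of $Q^n_Z$ whose general member is regular.

\noindent
Such a component has multiplicity $c(n)$ in $\CN_0$.
\end{thm}

\begin{proof}
{\em Step 1.}
We first count dimensions. Let $F$ be a component of $\CN_0$ dominating $\Omega$. By Proposition~\ref{product}, and because $\Lambda_A$ is countable, there are $n$ and components $C_H$, $C_Z$ such that $\mu(C_H\times C_Z)$ contains a dense open subset of $F$. Then $C_H$ dominates $U$ and $C_Z$ is dominant. Lemma~\ref{free}, equation \eqref{kH} and Lemma~\ref{dim} give
$$
\dim C_H=\dim U+\la2\rho_P,n\ra,\qquad\dim C_Z\le\dim Z+\la\kappa_Z,n\ra.
$$
Using Lemma~\ref{delta} and \eqref{kY}, we obtain
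\begin{equation}\label{count}
\dim(C_H\times C_Z)\le\dim Y+\la\kappa_Y,d\ra-\la\chi_\delta,n\ra.
\end{equation}
The integer $\la\chi_\delta,n\ra$ is the degree of the polynomial $\delta(\zeta(t))$ for $\zeta\in C_Z$, so it is nonnegative. But $\dim F=\dim Y+\la\kappa_Y,d\ra$. We conclude that $\la\chi_\delta,n\ra=0$, that $C_Z$ attains the bound of Lemma~\ref{dim}, and that $F$ is the closure of $\mu(C_H\times C_Z)$.

\medskip
{\em Step 2.}
We show that the general member of $C_Z$ is regular. The map $C_H\times C_Z\to F$ is injective, hence birational. Choose a divisor over $F$ in the normalization of $\CN$. At its general point, the normalization and the divisor are smooth, and the divisor is \'etale over $F$. So near a general point $(h_0,\zeta_0)\in C_H\times C_Z$ there is a holomorphic family
$$
\gamma_{h,\zeta,\eta}\in\CN,\qquad\gamma_{h,\zeta,0}=\mu(h,\zeta),
$$
whose parameters $(h,\zeta,\eta)$ identify a neighborhood of $(h_0,\zeta_0,0)$ with an open subset of the normalization.

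Suppose $\zeta_0(t_0)\in Z^\sing$. By Lemma~\ref{apart}, for $(t,h)$ near $(t_0,h_0)$ we may write $h(t)=u_h(t)a_h(t)\in UA$. Put
$$
\Psi_h(t,\zeta,\eta)=a_h(t)^{-1}\,\Pi(\gamma_{h,\zeta,\eta}(t)).
$$
Then $\Psi_h(t,\zeta,0)=\zeta(t)$.

Consider the set of $(t,h,\zeta,\eta)$ with $\Psi_h(t,\zeta,\eta)\in Z^\sing$. Near our base point it is finite over the space of parameters $(h,\zeta,\eta)$. By Lemmas~\ref{quotient} and~\ref{free}(3), the general member of each component of $\CN$ avoids $\Pi^{-1}(Z^\sing)$. Hence this set has codimension at least two. The same is then true of its slice at almost every fixed $h$. For such an $h$, the germ of $\Psi_h$ at $(t_0,\zeta_0,0)$ contradicts Proposition~\ref{rigid}.

\medskip
{\em Step 3.}
Conversely, let $n$, $C_H$, $C_Z$ satisfy (1)--(3). Then equality holds in \eqref{count}. Take a general point $(h,\zeta)\in C_H\times C_Z$, and put $\gamma_0=\mu(h,\zeta)$. We shall construct $c(n)$ smooth branches of $\CN$ through $\gamma_0$.

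Both $h$ and $\zeta$ are free. By (1) and Lemma~\ref{delta}, $\zeta$ misses the divisors with $c_D=0$. By Lemma~\ref{free}(3), it meets every other component $D$ of $\{f=0\}$ transversally, at points of $D^\circ$. Let $t_1,\dots,t_k$ be the roots of $f(\zeta(t))$, and let $D_i$ be the component containing $\zeta(t_i)$. Then
$$
c(n)=\prod_{i=1}^kc_{D_i}.
$$

Near $t_i$, write $h(t)=u(t)a(t)$ by Lemma~\ref{apart}. The curve $\Pi\gamma_0(t)=a(t)\zeta(t)$ meets $D_i^\circ$ transversally at $t_i$. Apply Lemma~\ref{sheets} at the point $\Pi\gamma_0(t_i)$ to obtain a neighborhood $O_i$ and sections $\sigma_{ij}$, for $1\le j\le c_{D_i}$. Define
$$
\phi_{ij}:U\times O_i\times\BD\to\CY,\qquad\phi_{ij}(u,z,\eps)=u\cdot\sigma_{ij}(z)_\eps.
$$
By \eqref{torsor}, Lemma~\ref{sheets} and the definition of $\iota$, these maps have the following properties.
\begin{itemize}
\item[(a)] Over $(O_i\setminus D_i)\times\BD$, each $\phi_{ij}$ is a trivialization of the torsor \eqref{torsor}.
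\item[(b)] For fixed $\eps\ne0$, the $\phi_{ij}$ are open embeddings in $\CY_\eps$. Their images cover $\Pi^{-1}(O_i)\cap\CY_\eps$ and are pairwise disjoint over $D_i$.
\item[(c)] $\phi_{ij}(u,z,0)=u\iota(z)$.
\end{itemize}

Choose disjoint small disks $\Delta_i$ around the $t_i$, whose closures are mapped into $O_i$ by $\Pi\gamma_0$. The open set $\CY^\flat=G\cdot\CY_f$ is smooth over the $\eps$-line. Away from the $t_i$, the section $\gamma_0$ lies in $\CY^\flat_d$. For each tuple $\bj=(j_1,\dots,j_k)$, we form a manifold $\CW_\bj$ as follows. Take the part of $\CY_d^\flat$ over $(\BP^1\setminus\{t_1,\dots,t_k\})\times\BD$. Using $\phi_{ij_i}$ and (a), glue $\Delta_i\times U\times O_i\times\BD$ to it along the open set where $t\ne t_i$ and $z\notin D_i$.

The manifold $\CW_\bj$ has a submersion to $\BP^1\times\BD$ and a map to $\CY_d$. For $\eps\neq0$, the latter is a local isomorphism to $Y^\reg_d$, by (b). For $\eps=0$, it factors through a local isomorphism to $(H^\circ\times^AZ^\reg)_d$, by (c) and Lemma~\ref{central}. The curve $\gamma_0$ lifts to a section $s_\bj$, given over $\Delta_i$ by $(u(t),a(t)\zeta(t),0)$. Its normal bundle in the fiber $\eps=0$ is a quotient of the sum of the normal bundles of $h$ and $\zeta$, so it is free.

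Lemma~\ref{kodaira} now gives a smooth germ $\CS_\bj$ of sections on which $\eps$ is a submersion. Its points with $\eps\ne0$ give free regular curves in $Y$. Hence $\CS_\bj$ maps to $\CN$, and $\dim\CS_\bj=\dim\CN$. The germ of $C_H\times C_Z$ at $(h,\zeta)$ maps injectively to the fiber $\eps=0$ of $\CS_\bj$. The two are smooth of the same dimension, so they are isomorphic. Since $\mu$ is injective and $(h,\zeta)$ is general, $\mu$ is an immersion at $(h,\zeta)$. It follows that $\CS_\bj$ embeds as a smooth branch of $\CN$, on which $\eps$ is a reduced equation of $\mu(C_H\times C_Z)$.

Different tuples give different branches. Indeed, let $\gamma\in\CS_\bj$ have $\eps\ne0$. Then $\Pi\gamma$ meets $D_i$ at exactly one point $t_i'\in\Delta_i$. By (b), the point $\gamma(t'_i)$ determines $j_i$.

\medskip
{\em Step 4.}
Finally, we show that $\CN$ has no other branch at $\gamma_0$. Let $\gamma_\nu\in\CN$ be a sequence tending to $\gamma_0$, with $\eps_\nu\ne0$. For large $\nu$, the curve $\Pi\gamma_\nu$ maps $\overline\Delta_i$ into $O_i$ and meets $D_i$ there exactly once. By (a) and (b), there is an index $j_i$ such that
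$$
\gamma_\nu(t)=\phi_{ij_i}(u_\nu(t),\Pi\gamma_\nu(t),\eps_\nu),\qquad t\in\overline\Delta_i,
$$
for a holomorphic map $u_\nu$ to $U$. Pass to a subsequence on which $\bj$ is constant. By (a), $u_\nu$ tends to $u$ uniformly on the boundary of $\Delta_i$. Since $U$ is an affine space, the maximum principle gives uniform convergence on $\Delta_i$. So the $\gamma_\nu$ lift to sections of $\CW_\bj$ tending to $s_\bj$, and they eventually lie in $\CS_\bj$.

Points with $\eps\ne0$ are dense in every branch of $\CN$, so the $\CS_\bj$ are all of the branches. There are $c(n)$ of them, and each contributes one to the multiplicity of $\CN_0$.
\end{proof}

\subsection{Periods of admissible varieties}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $b=(u,z)\in\Omega$ be general. The fiber $\CN_b$ is a family of cones over the $\eps$-line. Both $\CN$ and $\CN_0$ are flat over a neighborhood of $b$, so $\eps$ is not a zero divisor on $\CN_b$. The graded pieces of $\C[\CN_b]$ are therefore finitely generated $\C[\eps]$-modules with no $\eps$-torsion. Hence the fiber at $\eps=0$ has the same Hilbert series as the general fiber.

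For general $\eps$, the point $u\lambda(\eps)\sigma(z)$ is a general point of $Y$. The corresponding fiber is the reduced closure of the regular curves with that leading term, and has degree $p_Y(d)$.

The cycle of the fiber at $\eps=0$ is obtained by restricting the cycle of Theorem~\ref{cycle} to $b$. By Proposition~\ref{product}, it is the sum over $n$, $C_H$, $C_Z$ of $c(n)$ times the push-forward of
$$
\overline{(C_H)_u}\times\overline{(C_Z)_z}\subset Q^{(d,n)}_u(H)\times Q^n_z(Z)
$$
along a finite map of cones. For fixed $n$, the degrees of the cones $\overline{(C_Z)_z}$ add up to $p_Z(n)$. Those of the cones $\overline{(C_H)_u}$ add up to $p_H(d,n)$. Here we use right translation by $A$, and the fact that curves in $H^\circ$ are dense among the regular curves in $H$ with general leading term.

The cocharacters excluded by condition (1) of Theorem~\ref{cycle} contribute nothing to the asserted formula, since $c(n)=0$ if $p_Z(n)\neq0$ and $\la\chi_\delta,n\ra\ne0$. The sum is finite because $\CN_0$ has finitely many components.
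\end{proof}

\subsection{Periods of Fano manifolds}

\begin{proof}[Proof of Theorem~\ref{fano}]
Apply Theorem~\ref{main} to the group $G\times S$ and the central cocharacter $d=(0,\beta)$. The left side is $g_X(\beta)$ by Proposition~\ref{cox}.

Since $d$ is central, its left and right actions on $H$ agree, so $p_H(d,n)=p_H(0,n-d)$. The variety $H$ maps to the abelianization of $G\times S$, and every curve lies in a fiber. The fibers are copies of the spectrum of the Cox ring of $G/P^-$. Thus $p_H(d,n)$ vanishes unless $n=(e,\beta)$ with $e\in H_2(G/P^-)$. In that case it equals $g_{G/P^-}(e)$, again by Proposition~\ref{cox}.
\end{proof}

The factor $c(n)$ cannot be omitted. Let $\mathrm{SL}_2$ act on the plane $\BP^2$ of binary quadratic forms. Then $Z=\BA^2$, with coordinates the $U$-invariant coefficient and the discriminant. Where the first coordinate vanishes, the general fiber consists of two free orbits, one for each square root of the discriminant. The theorem becomes the identity
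$$
\frac1{\beta!^3}=\sum_{0\le 2e\le\beta}\frac1{e!^2}\cdot\frac{2^{\beta-2e}}{(\beta-2e)!\,(2\beta)!}.
$$

\section{Complements}

We evaluate the multiplicities $p_Z$ in two situations. In both, $X$ is a Fano manifold with an action of $G$.

\subsection{Smooth reductions}

Suppose $G$ is semisimple, and fix an ample line bundle on $X\times G/B$. Assume that the adjoint group acts freely on the semistable locus, that the unstable locus has codimension at least two, and that the quotient $M=(X\times G/B)/\!/G$ is Fano.

Then $\Pic(M)$ consists of the line bundles on $X\times G/B$ on which the center of $G$ acts trivially. It is a sublattice of finite index in the character lattice of $T\times S$. Thus a cocharacter $(e,\beta)$ defines a class in $H_2(M)$.

\begin{cor}\label{smooth}
Under these assumptions,
$$
g_X(\beta)=\sum_{e\in H_2(G/B^-)}g_{G/B^-}(e)\,g_M(e,\beta).
$$
\end{cor}

\begin{proof}
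By the assumption on codimension, the Cox ring of $M$ is
$$
(\C[Y]\otimes\C[G/U_B])^G=\C[Z].
$$
So $p_Z(e,\beta)=g_M(e,\beta)$ by Proposition~\ref{cox}. The inverse image of $\widehat M\subset Z$ in $Y\times\Spec\C[G/U_B]$ is the part of $\widehat X\times G/U_B$ over the semistable locus. The center of $G$ acts freely on $G/U_B$, so $G$ acts freely on this set, and it is a $G$-torsor over $\widehat M$. Hence $\pi$ is a $U_B$-torsor over $\widehat M$. It follows that $P=B$. Since $\widehat M$ meets every divisor of $Z$, it also follows that every $c_D$ equals $1$.
\end{proof}

For example, this applies to $\mathrm{SL}_2$ acting on $(\BP^1)^{2k}$ for $k\ge2$, with the anticanonical bundle. When $k=2$, the reduction is the del Pezzo surface of degree five.

\subsection{Complexity one}

Suppose the general $B$-orbit in $X$ has codimension one. Then the general orbit of $T\times S$ in $Z$ has codimension one, and the invariant functions on $Z$ are constant.

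Such factorial rings are classified by Hausen--Herppich--S\"u\ss\ \cite[Theorem 1.9]{HHS}. The ring $\C[Z]$ is generated by pairwise nonassociated primes $x_i$, $i\in I$, of weights $\chi_i$. Either there are no relations, or there are disjoint subsets $I_0,\dots,I_r\subset I$, with $r\ge2$, and monomials
$$
F_a=\prod_{i\in I_a}x_i^{l_i},
$$
such that the relations express $F_2,\dots,F_r$ as linear combinations of $F_0$ and $F_1$. No two of the $F_a$ are proportional. Let $b_a\in\BP^1$ be the value of $F_0/F_1$ at which $F_a$ vanishes.

Let $n$ be a cocharacter with $n_i=\la\chi_i,n\ra\ge0$ for all $i$. Let $\nu^a$ be the partition having $n_i$ parts equal to $l_i$ for each $i\in I_a$. These partitions have a common size $k$. Write $\ell$ for their total number of parts.

For $k>0$, let $\Hur(n)\subset M_{0,\ell+1}$ be the locus of pointed curves admitting a map of degree $k$ to $\BP^1$ with the following two properties. The first $\ell$ points form the fibers over the $b_a$, with multiplicities $\nu^a$. The last point maps to a fixed general value. By the Riemann--Hurwitz formula, $\Hur(n)$ is empty or has dimension $\ell-(r-1)k-2$. Put
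$$
\mathsf h(n)=\int_{\overline{\Hur(n)}}\psi_{\ell+1}^{\,\ell-(r-1)k-2},
$$
where the closure is taken in $\overline M_{0,\ell+1}$, and the integral over the empty set is zero. If $k=0$, or there are no relations, put $\mathsf h(n)=1$.

\begin{thm}\label{one}
For every Fano manifold $X$ with a $G$-action of complexity one,
$$
g_X(\beta)=\sum_e\,g_{G/P^-}(e)\,\frac{c(e,\beta)\,\mathsf h(e,\beta)}{\prod_{i\in I}\la\chi_i,(e,\beta)\ra!},
$$
where $e$ runs over the classes for which all $\la\chi_i,(e,\beta)\ra$ are nonnegative.
\end{thm}

\begin{proof}
If some $n_i$ is negative, then $p_Z(n)=0$. By Theorem~\ref{fano}, it suffices to show that otherwise $p_Z(n)=\mathsf h(n)/\prod_in_i!$. A generator which occurs in no relation contributes the factor $1/n_i!$. We may therefore discard such generators, and assume $k>0$.

Fix a general $z\in Z$. By Lemma~\ref{free}(3), the polynomials $x_i(\zeta(t))$ have $\ell$ distinct roots in all, for $\zeta$ in a dense set of the regular curves with leading term $z$. For such a curve, $F_0/F_1$ is a rational function of degree $k$, with profile $\nu^a$ over $b_a$ and value $(F_0/F_1)(z)$ at $\infty$.

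Conversely, suppose we are given such a function with labelled fibers. Let $x_i(t)$ be the polynomial with the corresponding roots and leading coefficient $x_i(z)$. The two sides of each relation have the same roots and the same leading coefficient, so we obtain a curve in $Z$. At each of its points at most one $F_a$ vanishes, so it is regular by the Jacobian criterion.

Let $\widetilde C\subset\C^\ell$ be the closure of the set of labelled configurations of roots. Forgetting the labels is a finite map of cones, of degree $\prod_in_i!$, from $\widetilde C$ onto the cone which defines $p_Z(n)$. Hence $\deg\widetilde C=p_Z(n)\prod_in_i!$.

The cone $\widetilde C$ is invariant under translation, so its degree is that of its image in $\BP(\C^\ell/\C)$. Kapranov's morphism $\overline M_{0,\ell+1}\to\BP(\C^\ell/\C)$ is an embedding on $M_{0,\ell+1}$, and pulls back the hyperplane class to $\psi_{\ell+1}$ \cite{Ka}. It maps $\overline{\Hur(n)}$ birationally onto that image. Thus $\deg\widetilde C=\mathsf h(n)$.
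\end{proof}

As a check, consider the Mukai--Umemura threefold \cite{MU}, a compactification of the quotient of $\mathrm{SL}_2$ by the binary icosahedral group. Here $\C[Z]$ is generated by sections $x_0,x_{12},x_{20},x_{30}$ of $-K,-K,-2K,-3K$, indexed by their highest weights. They satisfy Klein's relation
$$
x_{30}^2+x_{20}^3=x_0x_{12}^5,
$$
so $Z$ has $E_8$ singularities in codimension two. All $c_D$ equal $1$. In anticanonical degree two only $e=0$ contributes, and the profiles are $(2^6)$, $(3^4)$ and $(5,5,1,1)$. The only such cover is the map of modular curves $X_1(5)\to X(1)$, which has degree $12$ and two automorphisms. The formula gives $12/2=6$, the classical number of conics through a general point of the threefold.

\end{document}
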